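\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\Vp}{\mathcal{V}_p}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\step}[2]{\smallskip\noindent\underline{Step #1.} \emph{#2}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Varifolds minimizing the $L^p$ norm of the mean curvature]{Existence and partial regularity of varifolds minimizing the $L^p$ norm of the mean curvature}
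\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $n$-dimensional integral varifold in $\R^N$ which locally minimizes $\int(\mu+|H|^p)$, with $\mu\geq0$ and $p\geq\max\{2,n-1\}$, is smooth on an open and dense subset of its support. This covers the scale-invariant energy $\int|H|^n$ in every dimension and the Willmore energy $\int|H|^2$ in dimension three, both of which lie outside the range of Allard's theorem. As an application we obtain partially regular solutions of the clamped Plateau problem for these energies. The codimension and the multiplicity are arbitrary, and nothing is assumed about the second fundamental form.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to develop a regularity theory for $n$-dimensional varifolds that minimize
\[
  \W(V)=\int\big(\mu+|H|^p\big)\dd\|V\|,\qquad \mu\geq0,
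\]
for exponents at which the integrability of the mean curvature $H$ does not by itself give any $C^1$ regularity. The two classical examples are the Willmore energy, $p=2$, and the scale-invariant total mean curvature of Chen \cite{Che71}, $p=n$. Integral varifolds are the natural class in which to minimize them, since a bound on the mass and on $\int|H|^p$ is exactly what Allard's compactness theorem \cite{All72} requires. Existence is therefore easy, and the problem is to understand what the minimizers look like.

When $p>n$, every integral varifold with $H\in L^p$ is a $C^{1,1-n/p}$ submanifold on an open dense subset of its support by \cite{All72}, and even a $W^{2,p}$ submanifold by Duggan \cite{Dug86}. Mondino \cite{Mon14} constructed minimizers in Riemannian manifolds in this range, and asked about their regularity. The case $n=p=2$ is also well developed. Simon \cite{Sim93} proved the smoothness of limits of minimizing sequences of surfaces by comparison with biharmonic graphs, Sch\"atzle \cite{Sch10} treated the boundary value problem, and Rivi\`ere \cite{Riv08} proved regularity for weak critical points. More recently, Bi and Zhou \cite{BZ22} showed that integral $2$-varifolds with small Willmore energy and mass ratio close to one have bi-Lipschitz conformal parametrizations of class $W^{2,2}$. These works rely on tools specific to surfaces, such as the Gauss--Bonnet theorem and conformal coordinates.

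For $n\geq3$ and $p\leq n$ the results that we know of concern arbitrary varifolds. Menne proved decay estimates for the tilt at almost every point, and second order rectifiability \cite{Men12,Men13}. For $p=n$ his work also gives Reifenberg flatness when the energy is small and the mass ratio is close to one; see \cite{Men09} and the introduction of \cite{BZ22}. No classical regularity can hold in this generality when $p<n$: adding a dense family of spheres with $\sum r_i^{n-p}$ small makes the support the whole space at an arbitrarily small cost. There is a separate literature on curvature varifolds and on weak immersions, see for instance \cite{Hut86,Lan26}, but there the second fundamental form is controlled from the start.

Thus one has to use minimality, and the difficulty is to produce any competitor at all. The mean curvature of the image of a submanifold under a diffeomorphism involves its full second fundamental form, so nothing guarantees that a deformation of a minimizer has finite energy. As a result there is no Euler--Lagrange equation to start from, and no interpolation by cutoff functions. Replacing the minimizer in a ball is just as delicate, since the new piece has to cancel the conormal of a merely rectifiable slice exactly. We show that such a replacement exists when $p\geq n-1$.

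\subsection{Main results}

Throughout the paper we assume
\begin{equation}\label{eq:range}
  2\leq n<N,\qquad \max\{2,n-1\}\leq p<\infty,\qquad \mu\geq0.
\end{equation}
For $U\subset\R^N$ open, $\Vp(U)$ is the class of integral $n$-varifolds in $U$ whose first variation is represented by a mean curvature vector $H\in L^p_{\mathrm{loc}}(\|V\|)$. We call $V$ \emph{minimizing} if no compactly supported modification within $\Vp(U)$ decreases $\W$. The regular set $\Reg V$ consists of the points of $\spt V$ near which $V$ is an integer multiple of an embedded $C^2$ submanifold, and $\Sing V:=\spt V\setminus\Reg V$.

\begin{thm}[partial regularity]\label{thm:main}
Assume \eqref{eq:range} and let $V\in\Vp(U)$ be minimizing.
\begin{enumerate}[(i)]
\item The support of $V$ is countably $n$-rectifiable with locally finite $\Haus^n$ measure, and $\Reg V$ is open and dense in it.
\item $\Reg V$ is of class $C^{2,\gamma}$ for all $\gamma<\frac1{p-1}$, and of class $C^\infty$ on an open dense subset. If $p=2$, all of $\Reg V$ is $C^\infty$.
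\item There is $\delta_0=\delta_0(n,N)>0$ such that the set of singular points of lower density less than $1+\delta_0$ is $\Haus^{n-p}$-null if $p<n$, and empty if $p\geq n$. If $V$ has multiplicity one almost everywhere, then $\Haus^n(\Sing V)=0$.
\end{enumerate}
\end{thm}

To our knowledge, for $n\geq3$ and $n-1\leq p\leq n$ it was not known that a minimizer has even one regular point. Some restriction on the density is needed in (iii): three half-planes meeting at equal angles minimize $\int|H|^p$.

\begin{thm}[clamped Plateau problem]\label{thm:plateau}
Assume \eqref{eq:range}, and let $\Omega\Subset U$ be open and $V_0\in\Vp(U)$. Among the varifolds in $\Vp(U)$ that agree with $V_0$ outside $\overline\Omega$ there is one with least energy in $\overline\Omega$. Every such minimizer satisfies the conclusions of Theorem \ref{thm:main} in $\Omega$.
\end{thm}

For example, $V_0$ may be a compact smooth submanifold $M$ with boundary, and $U=\R^N\setminus\partial M$. The part of $M$ outside $\Omega$ then serves as clamped boundary data.

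The competitor used in the proof is a mollification of $V$ itself inside a ball, at a scale which shrinks to zero at the boundary sphere. When $p\geq n-1$, the sphere can be chosen so that the scale-invariant energy is small on \emph{every} ball centered on it. We deduce that, wherever $V$ has a definite amount of mass, it is flat at the scale of the mollification. The mollified object is then a smooth submanifold, its curvature near the sphere is negligible, and it exerts on the sphere the same force as $V$. This is done in the ambient space, because we have no control on how far the tangent planes rotate as one approaches the sphere.

Several ingredients come from earlier work. Mollification with a variable radius was used by Schoen and Uhlenbeck \cite{SU82} to build comparison maps. Smooth approximations defined by best-fitting planes are familiar in Reifenberg theory, see \cite{Nab18}. The exponent $n-1$ is that of the diameter bounds of Topping \cite{Top08} and Menne--Scharrer \cite{MS17}. The linearization in Section \ref{sec:lip} follows Allard and Brakke \cite{All72,Bra78}, and the density of the regular set is obtained from points of least multiplicity, as in \cite{Alm68,All72}.

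We do not treat $p<n-1$, so the Willmore energy in dimensions $n\geq4$ remains open. In that range the tubes $\mathbb S^{n-1}_\eps\times\R$ have vanishing mass and energy per unit length and cross every sphere, and a new way of cutting would be needed. We also do not know whether $\Haus^n(\Sing V)=0$ in higher multiplicity; for stationary varifolds this was announced only recently \cite{OAI26}.

\subsection{Structure of the paper}

Section \ref{sec:prelim} fixes the notation and selects the good spheres, and Section \ref{sec:exist} proves existence. In Section \ref{sec:reg} we state the $\eps$-regularity Theorem \ref{thm:eps} and derive Theorem \ref{thm:main} from it. Sections \ref{sec:lip} and \ref{sec:decay} contain its proof, whose central step is Proposition \ref{prop:replace}.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Varifolds}

We follow \cite{Sim83}. We write $z=(x,y)\in\R^n\times\R^k$ with $k=N-n$, and $\pi=\R^n\times\{0\}$. Open balls in $\R^N$ and in $\pi$ are denoted by $B_\rho(z)$ and $D_\rho(x)$. All planes have dimension $n$, and linear ones are identified with orthogonal projections. An integral varifold $V$ has weight $\|V\|$, multiplicity $\theta$ and tangent planes $P$, and $|\Sigma|$ is the multiplicity one varifold of a submanifold $\Sigma$. For $V\in\Vp(U)$,
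\begin{equation}\label{eq:fv}
  \int(\Div_PX+H\cdot X)\dd\|V\|=0\qquad\text{for all }X\in C^1_c(U;\R^N).
\end{equation}
We use the scale-invariant quantities
\begin{gather*}
  \Theta(z,\rho):=\frac{\|V\|(B_\rho(z))}{\omega_n\rho^n},\qquad
  \bH(z,\rho):=\Big(\rho^{p-n}\int_{B_\rho(z)}|H|^p\dd\|V\|\Big)^{1/p},\\
  \bE(z,\rho):=\min_S\Big(\rho^{-n-2}\int_{B_\rho(z)}\dist(\cdot,S)^2\dd\|V\|\Big)^{1/2}.
\end{gather*}
The minimum is over affine planes, and a plane attaining it is called \emph{optimal}. Weak closeness is measured by
\[
  \bF_{z,\rho}(V,W):=\sup_f\ \rho^{-n}\Big|\int f\Big(\frac{w-z}\rho,P\Big)\dd(V-W)(w,P)\Big|,
\]
where $|f|\leq1$, $\operatorname{Lip}f\leq1$ and $f(w,P)=0$ for $|w|\geq1$. If $V_j\to V$ as varifolds, then $\bF_{z,\rho}(V_j,V)\to0$ uniformly over balls in a compact set with radii bounded below.

We will need the following standard facts, which hold for every exponent $p>1$.
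\begin{enumerate}[(F1)]
\item \emph{Compactness} \cite[42.7, 42.8]{Sim83}. A sequence in $\Vp(U)$ with locally bounded mass and $\int|H|^p$ has a subsequence converging in $\Vp(U)$. The energy of open sets is lower semicontinuous, and a bound $\theta\geq Q$ passes to the limit.
\item \emph{Constancy} \cite[41.1]{Sim83}. A stationary integral varifold in a ball which is supported in a plane $S$ is an integer multiple of $|S|$.
\item \emph{Isoperimetric inequality} \cite[18.6]{Sim83}. For $V\in\Vp(U)$ and $0\leq f\in C^1_c(U)$,
\[
  \Big(\int f^{\frac n{n-1}}\dd\|V\|\Big)^{\frac{n-1}n}\leq C\int(|P\nabla f|+f|H|)\dd\|V\|.
\]
\item \emph{Monotonicity} \cite[\S17]{Sim83}. For $z\in\spt V$, $B_\rho(z)\subset U$ and $0<\sigma<\rho$,
\[
  \Theta(z,\sigma)\leq\Theta(z,\rho)\exp\Big(\int_\sigma^\rho\fint_{B_\tau(z)}|H|\dd\|V\|\dd\tau\Big).
\]
\end{enumerate}

We fix a radial, radially nonincreasing kernel $0\leq\phi\in C_c^\infty(B_1)$ with $\int_\pi\phi\dd\Haus^n=1$, and the exponent
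\[
  \alpha:=1-\frac1{2p},\qquad\text{so that}\qquad p(1-\alpha)=\frac12 .
\]
Unless otherwise stated, constants depend only on $n,N,p$ and on the multiplicity $Q$ introduced in Section \ref{sec:reg}.

\subsection{Small mass and good radii}

The isoperimetric inequality implies that small mass persists at smaller scales.

\begin{lemma}\label{lem:small}
There is $c_0\in(0,\frac14)$, with $2c_0\omega_n\sup\phi<1$, such that the following holds for $V\in\Vp(B_R(z))$.
\begin{enumerate}[(i)]
\item If $\Theta(z,R)\leq c_0$ and $\bH(z,R)^p\leq c_0$, then $\Theta(z',\rho)\leq c_0$ whenever $B_\rho(z')\subset B_{R/2}(z)$ and $\rho\geq R/16$.
\item If $2t\leq R$, $\Theta(z,t)>c_0$ and $\bH(z,\rho)^p\leq c_0$ for all $\rho\in[t,R]$, then $\Theta(z,R)>c_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R=1$. Since $|H|\leq1+|H|^p$, (F3) applied to a cutoff function gives $\|V\|(B_{1/2}(z))\leq Cc_0^{n/(n-1)}$. This is at most $c_0\omega_n16^{-n}$ for small $c_0$, which proves (i). If (ii) failed, applying (i) successively at the radii $2^{-i}R\geq2t$ would give $\Theta(z,t)\leq c_0$.
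\end{proof}

The next lemma contains the only use of the hypothesis $p\geq n-1$.

\begin{lemma}[good radius]\label{lem:radius}
Let $V\in\Vp(B_1)$ with $\|V\|(B_1)\leq M$ and $\bH(0,1)\leq E$, where $E>0$. For $w\in\spt V\cap B_{1/2}$ define
\[
  G(w)^p:=\int_0^{1/2}\tau^{1/2}\fint_{B_\tau(w)}|H|^p\dd\|V\|\,\frac{\mathrm d\tau}\tau .
\]
Then for $\|V\|$-almost every $w\in B_{1/2}$,
\begin{equation}\label{eq:Gmono}
  \Theta(w,t)\geq\exp\big(-Ct^\alpha G(w)\big)\qquad\text{for all }t\leq\tfrac12 .
\end{equation}
Moreover there is $r\in(\frac18,\frac14)$ such that, with $A_t:=\{w\in B_{1/2}:||w|-r|<t\}$,
\begin{gather}
  \int_{A_t}\big(E^p+|H|^p+G^p\big)\dd\|V\|\leq CE^pt\qquad\text{for all }t>0,\label{eq:strip}\\
  \bH(z,\rho)^p\leq CE^p\Big(1+\frac{||z|-r|}\rho\Big)\qquad\text{for all }z\in B_{3/8},\ \rho\leq\tfrac18.\label{eq:wall}
\end{gather}
Here $C$ also depends on $M$.
\end{lemma}

\begin{proof}
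H\"older's inequality with respect to $\mathrm d\tau/\tau$ gives $\int_0^t\fint_{B_\tau(w)}|H|\dd\|V\|\dd\tau\leq Ct^\alpha G(w)$. Thus \eqref{eq:Gmono} follows from (F4) at every point of density at least one.

A ball $B_\tau(v)$ is a union of $C(N)$ sets of diameter less than $\tau$, and each of them is contained in $B_\tau(w)$ for all of its points $w$. Hence $\int_{B_\tau(v)\cap B_{1/2}}\|V\|(B_\tau(w))^{-1}\dd\|V\|(w)\leq C$, and Fubini's theorem gives $\int_{B_{1/2}}G^p\dd\|V\|\leq CE^p$. Push the measure $(E^p+|H|^p+G^p)\|V\|\res B_{1/2}$ forward by $w\mapsto|w|$. The weak type estimate for its maximal function on the line yields a radius with \eqref{eq:strip}. Finally, \eqref{eq:wall} holds because $B_\rho(z)\subset A_{\rho+||z|-r|}$ and $\rho^{p-n}\leq\rho^{-1}$.
\end{proof}

\section{Local minimizers and the Plateau problem}\label{sec:exist}

Write $\W(V;O):=\int_O(\mu+|H|^p)\dd\|V\|$.

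\begin{defn}
A varifold $V\in\Vp(U)$ is \emph{minimizing in $U$} if $\W(V;O)\leq\W(V';O)$ whenever $O\Subset U$ is open and $V'\in\Vp(U)$ agrees with $V$ outside a compact subset of $O$.
\end{defn}

This property is inherited by open subsets. Rescaling $B_\rho(z)$ to $B_1$ preserves it, with $\mu$ replaced by $\mu\rho^p$.

\begin{proof}[Proof of Theorem \ref{thm:plateau}]
Test \eqref{eq:fv} with $X(z)=\chi(z)z$, where $\chi\in C^1_c(U)$ equals one near $\overline\Omega$. For every admissible $V$ we get
\[
  n\|V\|(\overline\Omega)\leq C+C\,\|V\|(\overline\Omega)^{1-1/p}\,\W(V;\overline\Omega)^{1/p},
\]
with $C$ depending on $V_0$, $\Omega$ and $\chi$. So a minimizing sequence has bounded mass, even if $\mu=0$. By (F1) a subsequence converges to an admissible varifold. The limit has least energy, by lower semicontinuity on a neighborhood of $\overline\Omega$ and because the energy outside $\overline\Omega$ is fixed. Any solution is minimizing in $\Omega$, so Theorem \ref{thm:main} applies to it.
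\end{proof}

\section{Main regularity theorems}\label{sec:reg}

\subsection{Flatness and the $\eps$-regularity theorem}

Fix an integer $Q\geq1$ and $\kappa\in(0,\frac1{32})$ such that $(Q+1)(1-\kappa^2)^{n/2}>Q+\frac12$.

\begin{defn}
A varifold $V\in\Vp(B_\rho(z))$ is \emph{$\delta$-flat in $B_\rho(z)$} if $\theta\geq Q$ almost everywhere in this ball and
\[
  \Theta(z,\rho)\leq Q+\tfrac12,\qquad\Theta(z,\kappa\rho)>c_0,\qquad\bE(z,\rho)+\bH(z,\rho)\leq\delta .
\]
\end{defn}

\begin{lemma}\label{lem:flat}
For every $\eta>0$ there is $\delta>0$ with the following property. If $V$ is $\delta$-flat in $B_\rho(z)$ and $S$ is an optimal plane, then $\dist(z,S)\leq2\kappa\rho$, and
\[
  \bF_{z',\rho'}(V,Q|S|)\leq\eta,\qquad\Theta(z',\rho')\leq Q+\tfrac14
\]
whenever $B_{\rho'}(z')\subset B_{3\rho/4}(z)$ and $\rho'\geq\eta\rho$.
\end{lemma}

\begin{proof}
Let $V_j$ be $\delta_j$-flat in $B_1$, with $\delta_j\to0$. Since $B_\kappa$ carries a definite mass, a subsequence of the optimal planes converges to a plane $S$ meeting $\overline B_\kappa$. By (F1) and (F2), a further subsequence of $V_j$ converges to $Q'|S|$ for an integer $Q'\geq Q$. The mass bound gives $Q'(1-\kappa^2)^{n/2}\leq Q+\frac12$, so $Q'=Q$. The lemma follows by contradiction.
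\end{proof}

\begin{thm}[$\eps$-regularity]\label{thm:eps}
There are $\eps,C>0$, depending only on $n,N,p,Q$, such that the following holds. Let $V$ be minimizing in $B_R(z_0)$, with $z_0\in\spt V$, $\theta\geq Q$ almost everywhere, and
\[
  \Theta(z_0,R)\leq Q+\tfrac12,\qquad\bE(z_0,R)+\bH(z_0,R)+\mu^{1/p}R\leq\eps .
\]
Then $V=Q|\Gamma|$ in $B_{R/8}(z_0)$, where $\Gamma$ is a $C^{1,\alpha}$ graph over a plane, and
\begin{equation}\label{eq:morrey}
  \bH(z,\rho)\leq C(\rho/R)^\alpha\qquad\text{for all }z\in\spt V\cap B_{R/8}(z_0),\ \rho\leq R/4 .
\end{equation}
\end{thm}

The proof is given in the next two sections. First we draw its consequences.

\subsection{Higher regularity}

\begin{thm}\label{thm:higher}
In Theorem \ref{thm:eps}, $\Gamma\cap B_{R/8}(z_0)$ is of class $C^{2,\gamma}$ for all $\gamma<\frac1{p-1}$. It is $C^\infty$ on $\{H\neq0\}$ and in the interior of $\{H=0\}$, and everywhere if $p=2$.
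\end{thm}

\begin{proof}
All statements here are local, and constants may depend on $V$. Near a given point, write $\Gamma$ as the graph of a function $u$ with $|Du|$ small, and let $g_{ij}=\delta_{ij}+\partial_iu\cdot\partial_ju$. By \eqref{eq:fv}, $u$ solves the minimal surface system with right hand side in $L^p$. The area integrand is uniformly convex for small gradients, so difference quotients give $u\in W^{2,2}$. Then $H$ is the normal part of $(0,L)$, where $L:=g^{ij}\partial_{ij}u$. In particular $|H|^2=\langle ML,L\rangle$ for a positive definite matrix $M$ depending smoothly on $Du$. Apply the scalar $W^{2,p}$ theory \cite[Ch.~9]{GT01} to $u$ minus its first order Taylor polynomial at $x$. Together with \eqref{eq:morrey} it gives
\begin{equation}\label{eq:hess}
  \int_{D_\rho(x)}|D^2u|^p\leq C\rho^{n-p(1-\alpha)}=C\rho^{n-1/2}.
\end{equation}

The graphs of $u+t\psi$ with $\psi\in C^2_c$ are now admissible competitors. Differentiating $\int(\mu+\langle ML,L\rangle^{p/2})\sqrt{\det g}$ at $t=0$, we find
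\begin{equation}\label{eq:EL}
  \int v\cdot g^{ij}\partial_{ij}\psi=\int B\cdot D\psi,\qquad v:=p\sqrt{\det g}\,\langle ML,L\rangle^{\frac p2-1}ML,
\end{equation}
where $B=B(Du,D^2u)$ satisfies $|B|\leq C(1+|D^2u|^p)$. The trace inequality of Meyers and Ziemer \cite{MZ77} says that $\int|f|\dd\sigma\leq C\int|Df|$ for $f\in C^1_c(\R^n)$, provided that $\sigma(D_\rho(x))\leq C\rho^{n-1}$ for all discs. By \eqref{eq:hess}, the right hand side of \eqref{eq:EL} is therefore bounded by $C\|D^2\psi\|_{L^1}$.

We improve the integrability of $v$ by duality. Suppose that $v\in L^{q_0}$, which is true for $q_0=p'$, and let $q_0<q<\infty$ with $\frac1q\geq\frac1{q_0}-\frac1n$. Given $\chi\in C_c^\infty$, solve $g^{ij}\partial_{ij}\psi=\chi$ in a disc with zero boundary values. Then $\psi\in C^{2,\alpha}$ and
\[
  \|\psi\|_{W^{1,q_0'}}\leq C\|\psi\|_{W^{2,q'}}\leq C\|\chi\|_{L^{q'}} .
\]
Testing \eqref{eq:EL} with $\eta\psi$, for a cutoff function $\eta$, gives $|\int\eta v\cdot\chi|\leq C\|\chi\|_{L^{q'}}$. Iterating, $v\in L^q$ for all $q<\infty$, and the same follows for $L$, $D^2u$ and $B$.

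We can thus rewrite \eqref{eq:EL} as
\[
  \int v\cdot\partial_j(g^{ij}\partial_i\psi)=\int\tilde B\cdot D\psi,\qquad\tilde B^i=B^i+v\,\partial_jg^{ij}\in L^q .
\]
Repeat the duality argument with the solution of $\partial_j(g^{ij}\partial_i\psi)=\Div\chi$, which lies in every $W^{2,q}$ and satisfies $\|\psi\|_{W^{1,q'}}\leq C\|\chi\|_{L^{q'}}$. This gives $v\in W^{1,q}$ for all $q<\infty$. Now $L$ is a function of $(Du,v)$ which is smooth in $Du$ and $\frac1{p-1}$-H\"older in $v$. So $L\in C^\gamma$ and $u\in C^{2,\gamma}$ for all $\gamma<\frac1{p-1}$.

Where $H\neq0$, and everywhere if $p=2$, the relations between $L$, $v$, $B$ and the derivatives of $u$ are smooth. If $u\in C^{l,\gamma}$ there, with $l\geq2$, then $\tilde B\in C^{l-2,\gamma}$, and Schauder estimates give first $v\in C^{l-1,\gamma}$ and then $u\in C^{l+1,\gamma}$. In the interior of $\{H=0\}$ we bootstrap the equation $L=0$ instead.
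\end{proof}

\subsection{Partial regularity}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) By Lemma \ref{lem:density} below, $\int_{B_\rho(z)}(1+|H|^p)\dd\|V\|\geq c\rho^n$ for all $z\in\spt V$ and all small $\rho$. Therefore
\begin{equation}\label{eq:support}
  \Haus^n\res\spt V\leq C(1+|H|^p)\|V\|,
\end{equation}
which proves the claims about the support. Let $O\subset U$ be an open set meeting $\spt V$, and let $Q$ be the essential minimum of $\theta$ in $O$. At almost every $z\in O$ with $\theta(z)=Q$ we have $\Theta(z,\rho)\to Q$, $\bE(z,\rho)\to0$ and $\bH(z,\rho)\to0$ as $\rho\to0$. By Theorems \ref{thm:eps} and \ref{thm:higher} these points are regular, so $O$ meets $\Reg V$.

(ii) Theorem \ref{thm:eps} applies in small balls around any regular point. The claim follows from Theorem \ref{thm:higher}, since the union of $\{H\neq0\}$ and the interior of $\{H=0\}$ is open and dense in $\Reg V$.

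(iii) We have $\bH(z,\rho)\to0$ at every point if $p\geq n$. If $p<n$ this holds outside an $\Haus^{n-p}$-null set, by the usual density theorem, because $|H|^p\|V\|$ vanishes on $\Haus^n$-null sets. Let $z\in\spt V$ be such a point, with $\Theta(z,\rho_j)<1+\delta_0$ for some $\rho_j\to0$. A subsequence of the rescalings of $V$ converges in $B_1$ to a stationary integral varifold $W$ of mass at most $(1+\delta_0)\omega_n$, and $0\in\spt W$ by Lemma \ref{lem:density}. For small $\delta_0$, Allard's theorem \cite[24.2]{Sim83} shows that $W$ is a $C^1$ submanifold of multiplicity one near $0$. Hence, for some small $\sigma$ and large $j$, Theorem \ref{thm:eps} applies with $Q=1$ in $B_{\sigma\rho_j}(z)$, and $z$ is regular. The last assertion now follows from \eqref{eq:support}.
\end{proof}

\section{Density bound and Lipschitz approximation}\label{sec:lip}

\subsection{Lower bound on the mass}

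\begin{lemma}[density lower bound]\label{lem:density}
There is $\eps_0>0$ such that, if $V$ is minimizing in $B_\rho(z)$, $z\in\spt V$ and $\bH(z,\rho)\leq\eps_0$, then $\Theta(z,\rho)>c_0$.
\end{lemma}

\begin{proof}
Let the ball be $B_1$ and suppose that $\Theta(0,1)\leq c_0$. Take $r$ from Lemma \ref{lem:radius} with $E=\eps_0$, and let $t<\frac1{16}$ and $w\in A_t$. For small $\eps_0$, Lemma \ref{lem:small}(i) gives $\Theta(w,\frac18)\leq c_0$, and \eqref{eq:wall} gives $\bH(w,\tau)^p\leq c_0$ for $t\leq\tau\leq\frac18$. Hence $\Theta(w,t)\leq c_0$ by Lemma \ref{lem:small}(ii). By \eqref{eq:Gmono} we get $G\geq ct^{-\alpha}$ almost everywhere in $A_t$, and then \eqref{eq:strip} implies
\[
  \|V\|(A_t)\leq Ct^{1+p\alpha}=o(t).
\]
Multiplying the vector field in \eqref{eq:fv} by a cutoff function with gradient at most $C/t$ supported in $A_t$, we conclude that $V\res(B_1\setminus B_r)\in\Vp(B_1)$. This is a competitor, so $H=0$ in $B_r$. Since $0\in\spt V$, (F4) applied at points of density at least one tending to $0$ gives $\Theta(0,r)\geq1$. This contradicts Lemma \ref{lem:small}(i).
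\end{proof}

\subsection{Linearization}

The rest of this section does not use minimality.

\begin{lemma}[blow-up]\label{lem:blowup}
Let $V_j\in\Vp(B_{1/2})$ have multiplicity at least $Q$ and converge to $Q|\pi|$. Suppose that
\[
  \int|y|^2\dd\|V_j\|\leq E_j^2,\qquad\int|H_j|^p\dd\|V_j\|\leq E_j^p,\qquad0<E_j\to0 .
\]
Then there are $h,f:D_{1/2}\to\R^k$ with $\|h\|_{L^2},\|f\|_{L^p}\leq1$ and $\Delta h=f$ such that, along a subsequence,
\begin{gather}
  E_j^{-1}\int\chi\,y\dd\|V_j\|\to Q\int_\pi\chi h,\qquad
  E_j^{-2}\int\chi\,|y-E_j\ell(x)|^2\dd\|V_j\|\to Q\int_\pi\chi|h-\ell|^2,\label{eq:strong}\\
  E_j^{-p}|H_j|^p\|V_j\|\rightharpoonup\nu\geq Q|f|^p\Haus^n\res\pi,\label{eq:lsc}
\end{gather}
for all $\chi\in C_c(B_{1/2})$ and all affine maps $\ell:\pi\to\R^k$.
\end{lemma}

\begin{proof}
Define $f$ so that $Qf\Haus^n\res\pi$ is a weak limit of the $y$-components of $E_j^{-1}H_j\|V_j\|$. H\"older's inequality gives \eqref{eq:lsc}. In what follows, constants may depend on the compact subset of $B_{1/2}$ under consideration.

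\step1{Tilt and equi-integrability.}
Let $T:=|P-\pi|$, in the Hilbert--Schmidt norm. For $X=\chi^2(0,y)$ we have $\Div_PX\geq\frac12\chi^2T^2-2|\chi||\nabla\chi|T|y|$, so \eqref{eq:fv} gives $\int\chi^2T^2\dd\|V_j\|\leq CE_j^2$. Then (F3) shows that $\chi^2|y|^2/E_j^2$ is bounded in $L^{n/(n-1)}(\|V_j\|)$. Hence
\begin{equation}\label{eq:equi}
  \int_{Z_j}|y|^2\dd\|V_j\|=o(E_j^2)
\end{equation}
whenever the sets $Z_j$ lie in a fixed compact set and $\|V_j\|(Z_j)\to0$. It therefore suffices to work in a ball $B_\rho(z_0)$ with $z_0=(x_0,0)$ and $B_{4\rho}(z_0)\Subset B_{1/2}$.

\step2{Lipschitz approximation.}
For a small constant $\gamma$, let $K_j$ be the closure of the set of $z\in B_{2\rho}(z_0)$ with density at least $Q$ such that
\[
  \fint_{B_\tau(z)}(|H_j|^2+T^2)\dd\|V_j\|\leq\gamma^2\qquad\text{for all }\tau\leq\rho .
\]
By Besicovitch's theorem, $\|V_j\|(B_{2\rho}(z_0)\setminus K_j)\leq C\gamma^{-2}E_j^2$. For large $j$, (F4) gives
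\begin{equation}\label{eq:pinch}
  Qe^{-\gamma}\leq\Theta(z,\tau)\leq(Q+\tfrac14)e^\gamma\qquad\text{for }z\in K_j,\ \tau<\rho .
\end{equation}
In particular $\theta=Q$ almost everywhere on $K_j$, and $\sup_{K_j}|y|\to0$.

We claim that, given $\eta>0$, a small enough $\gamma$ ensures
\begin{equation}\label{eq:Kflat}
  \bF_{z,\tau}(V_j,Q|z+\pi|)\leq\eta\qquad\text{for }z\in K_j,\ \tau\leq\gamma\rho .
\end{equation}
Indeed, any limit of such rescalings as $\gamma\to0$ is a stationary integral varifold in $\R^N$ with $P=\pi$ almost everywhere. Its weight is invariant under translations along $\pi$, so it is a sum of planes parallel to $\pi$ with integer multiplicities. Its mass ratios at the origin lie in $[Q,Q+\frac14]$ at all scales, so it equals $Q|\pi|$.

Fix $\eta$ small, and then $\gamma$. Suppose that $z,z'\in K_j$ satisfy $\tau:=2|z-z'|\leq\gamma\rho$ and $|y-y'|>\tau/4$. Then $B_{\tau/8}(z')$ has mass at least $c\tau^n$ by \eqref{eq:pinch} and lies at distance at least $\tau/8$ from $z+\pi$, contradicting \eqref{eq:Kflat}. So $|y-y'|\leq\frac12|z-z'|$ for close pairs, and the same holds for distant pairs when $j$ is large. Thus $K_j$ is the graph, over a compact set $F_j$, of a $1$-Lipschitz function $u_j:\pi\to\R^k$.

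Let $x\in D_\rho(x_0)\setminus F_j$ and $\tau=\dist(x,F_j)$, which tends to zero uniformly. Let $(x',y')\in K_j$ with $|x-x'|=\tau$. By \eqref{eq:Kflat} at scale $4\tau$, the ball $B_\tau((x,y'))$ has mass at least $c\tau^n$, and it misses $K_j$. Vitali's lemma applied to the discs $D_\tau(x)$ gives $\Haus^n(D_\rho(x_0)\setminus F_j)\leq CE_j^2$.

\step3{Passage to the limit.}
Almost everywhere on $K_j$ we have $|Du_j|\leq CT$. Steps 1 and 2 then show that $u_j/E_j$ is bounded in $W^{1,2}(D_\rho(x_0))$, so a subsequence converges to some $h$, weakly in $W^{1,2}$ and strongly in $L^2$. The area formula on $K_j$ and \eqref{eq:equi} on its complement give \eqref{eq:strong}. Finally test \eqref{eq:fv} with $X=\chi e$, where $e\perp\pi$ is constant and $\chi\in C^1_c(B_\rho(z_0))$ is independent of $y$ near $\pi$. Since $|Pe|\leq T|e|$, the complement of $K_j$ contributes $O(E_j^2)$ to the divergence term, and
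\[
  Q\int_\pi D\chi\cdot D(u_j\cdot e)+\int\chi\,H_j\cdot e\dd\|V_j\|=O(E_j^2).
\]
Dividing by $E_j$ we obtain $\Delta h=f$.
\end{proof}

Consider a sequence $V_j$ of $\delta_j$-flat varifolds in unit balls, with $\delta_j\to0$. After rigid motions, $\pi$ is an optimal plane and the centers are $z_j=(0,y_j)$. We call this \emph{standard position}. By Lemma \ref{lem:flat}, $|y_j|\leq\frac1{16}$ for large $j$ and $V_j\to Q|\pi|$ in $B_{1/2}$. So Lemma \ref{lem:blowup} applies with any positive $E_j\to0$ that bounds both $\bE(z_j,1)$ and $\bH(z_j,1)$.

\begin{lemma}[persistence of flatness]\label{lem:persist}
There are $\vartheta\in(0,\frac18)$ and $C$ such that for every $\delta>0$ there is $\eps_1>0$ with the following property. Let $V\in\Vp(B_R(z))$ have multiplicity at least $Q$, let $t\leq\kappa R/2$, and suppose that
\[
  \Theta(z,R)\leq Q+\tfrac12,\qquad\bE(z,R)\leq\eps_1,\qquad\Theta(z,t)>c_0,\qquad\sup_{t\leq\tau\leq R}\bH(z,\tau)\leq\eps_1 .
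\]
Then for every radius $\rho=\vartheta^iR\geq2t/\kappa$, $i\geq0$, the varifold $V$ is $\delta$-flat in $B_\rho(z)$ and
\begin{equation}\label{eq:persist}
  \rho^{-\alpha}\bE(z,\rho)\leq R^{-\alpha}\bE(z,R)+C\sup_{\rho\leq\tau\leq R}\tau^{-\alpha}\bH(z,\tau).
\end{equation}
\end{lemma}

\begin{proof}
We first find $\vartheta,\delta_1,C_1$ such that $\delta_1$-flatness in $B_\rho(z)$ implies
\begin{equation}\label{eq:onestep}
  \bE(z,\vartheta\rho)\leq\tfrac12\vartheta^\alpha\bE(z,\rho)+C_1\bH(z,\rho).
\end{equation}
Given $\vartheta$, suppose that this fails for $\delta_1=1/j$ and $C_1=j$, and put the counterexamples in standard position. Then $E_j:=\bE(z_j,1)>0$ and $\bH(z_j,1)=o(E_j)$, so the blow-up $h$ is harmonic. Taking for $\ell$ its Taylor polynomial at $0$ in \eqref{eq:strong}, we get $\limsup\bE(z_j,\vartheta)/E_j\leq C\vartheta$. This is a contradiction once $C\vartheta<\frac12\vartheta^\alpha$.

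Now let $\rho_i=\vartheta^iR$. For small $\eps_1$, Lemma \ref{lem:small}(ii) gives $\Theta(z,\kappa\rho_i)>c_0$ as long as $\kappa\rho_i\geq2t$. By induction, \eqref{eq:onestep} gives $\bE(z,\rho_i)\leq(1+2C_1)\eps_1$ and Lemma \ref{lem:flat} gives $\Theta(z,\rho_i)\leq Q+\frac12$. This proves flatness, and \eqref{eq:persist} follows by iterating \eqref{eq:onestep}.
\end{proof}

\section{Smooth replacement and excess decay}\label{sec:decay}

\subsection{The comparison surface}

Let $V$ be $E$-flat in $B_1$, with $E>0$. Take $G$ and $r$ from Lemma \ref{lem:radius}, and set $d(z):=r-|z|$. Fix a smooth function $\zeta$ on $[0,\infty)$ with $0\leq\zeta'\leq\frac1{20}$, which equals $\tau/20$ for $\tau\leq\frac12$ and is constant on $[1,\infty)$. For a parameter $\lambda\in(0,\frac1{16})$, the scale of mollification at $z\in B_r$ is $s(z):=\lambda\zeta(d(z)/\lambda)$. It satisfies
\[
  \tfrac1{40}\min\{d,\lambda\}\leq s\leq\tfrac1{20}\min\{d,\lambda\},\qquad|Ds|\leq\tfrac1{20},\qquad|D^ls|\leq C_ls^{1-l}.
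\]
Define the local mass by
\[
  m(z):=s(z)^{-n}\int\phi\Big(\frac{w-z}{s(z)}\Big)\dd\|V\|(w).
\]
Where $m(z)>0$, consider the probability measure proportional to $\phi((w-z)/s(z))\dd\|V\|(w)$. Let $b(z)$ and $\Lambda(z)$ be the mean and the covariance matrix of $(w-z)/s(z)$ with respect to it. When the $k$ smallest eigenvalues of $\Lambda(z)$ are strictly below the others, let $\Pi(z)$ be the orthogonal projection onto the span of their eigenvectors. We set
\[
  \Sigma:=\{z\in B_r:\ m(z)>Q/2,\ \Pi(z)\text{ is defined},\ \Pi(z)b(z)=0\}.
\]
In other words, $\Sigma$ consists of the points that see a definite mass and lie on their own best-fitting plane.

\begin{lemma}\label{lem:local}
There are $\eta_0,C>0$, independent of $\lambda$, such that the following holds. Let $z_0\in B_r$, $s_0=s(z_0)$, and let $S$ be an affine plane with
\[
  \bF_{z_0,5s_0}(V,Q|S|)\leq\eta_0,\qquad\beta^2:=s_0^{-n-2}\int_{B_{4s_0}(z_0)}\dist(\cdot,S)^2\dd\|V\|\leq\eta_0^2 .
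\]
Then $\Sigma$ coincides in $B_{s_0}(z_0)$ with the graph of a smooth function $g:S\cap B_{3s_0/2}(z_0)\to S^\perp$, and $|D^lg|\leq C\beta s_0^{1-l}$ for $0\leq l\leq3$.
\end{lemma}

\begin{proof}
We may assume that $s_0=1$ and $S=\pi$. On $B_2(z_0)$ we have $0.9\leq s\leq1.1$, the derivatives of $s$ are bounded, and all the integrals above only involve $V\res B_{4}(z_0)$. For the varifold $Q|\pi|$ one has $m=Q$ on $\pi$, and $\Lambda\geq c\pi$ wherever $m\geq Q/8$. So for small $\eta_0$ there is $c_1\in(0,\frac14)$ such that $m>3Q/4$ on $B_2(z_0)\cap\{|y|\leq c_1\}$, and the $xx$-block of $\Lambda$ is uniformly positive definite on $Z:=B_2(z_0)\cap\{m>Q/4\}$.

Let $\bar y(z)$ be the mean of the $y$-coordinate of $w$, so that the $y$-component of $b$ is $(\bar y-y)/s$. The function $\bar y$ and the $xy$- and $yy$-blocks of $\Lambda$ are $O(\beta)$ in $C^3(Z)$: each of them contains the $y$-coordinate of $w$ as a factor under an integral, and derivatives in $z$ do not affect this factor. The spectral projection is a smooth function of the matrix, and equals $\pi^\perp$ when those two blocks vanish. Hence $\Pi$ is defined on $Z$ and $\Pi-\pi^\perp=O(\beta)$ in $C^3(Z)$.

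Since $\pi^\perp$ is injective on the range of $\Pi$, the equation $\Pi b=0$ is equivalent to $\pi^\perp\Pi b=0$, that is, to
\begin{equation}\label{eq:fixed}
  y=\Psi(x,y):=\bar y+s\,\pi^\perp(\Pi-\pi^\perp)b,\qquad\text{where }\|\Psi\|_{C^3(Z)}\leq C\beta .
\end{equation}
Every solution in $Z$ has $|y|\leq C\beta<c_1$. For $(x,0)\in B_{3/2}(z_0)$, the map $\Psi(x,\cdot)$ is a contraction of $\{|y|\leq c_1\}$. Its fixed point is $g(x)$, and the implicit function theorem gives the estimates.
\end{proof}

\begin{prop}[smooth replacement]\label{prop:replace}
There are $\lambda_0,C>0$ such that for every $\lambda<\lambda_0$ there is $\eps_\lambda>0$ with the following property. If $V$ is $E$-flat in $B_1$ with $0<E\leq\eps_\lambda$, then $\Sigma$ is a smooth $n$-dimensional submanifold, relatively closed in $B_r$, with
\begin{equation}\label{eq:layer}
  \Haus^n(\Sigma)\leq C,\qquad\int_{\Sigma\cap\{d<2\lambda\}}|H_\Sigma|^p\dd\Haus^n\leq C\lambda^{1/2}E^p,
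\end{equation}
and
\[
  V':=V\res(B_1\setminus B_r)+Q|\Sigma|\in\Vp(B_1).
\]
\end{prop}

\begin{proof}
\step1{Flatness at the scale of the mollification.}
Let $z\in B_r$ satisfy $\Theta(z,s(z))>c_0$. By \eqref{eq:wall}, $\bH(z,\tau)^p\leq CE^p/\lambda$ for $s(z)\leq\tau\leq\frac18$. We also have $\bE(z,\frac18)\leq CE$, and $\Theta(z,\frac18)\leq Q+\frac12$ by Lemma \ref{lem:flat}. So Lemma \ref{lem:persist} applies with $R=\frac18$, $t=s(z)$ and any prescribed $\delta$, if $\lambda_0$ and $\eps_\lambda$ are small.

Let $\rho(z)$ be the smallest radius of the form $\vartheta^i/8$ which is at least $400s(z)/\kappa$. It is comparable to $s(z)$. The varifold $V$ is $\delta$-flat in $B_{\rho(z)}(z)$, and $\Theta(z,\tau)\leq C$ for $\rho(z)\leq\tau\leq\frac12$.

Take $w\in\spt V\cap B_{s(z)}(z)$, $\rho(z)\leq\tau\leq\frac18$ and $\sigma\in[2\tau,3\tau]$. Since $B_\tau(z)\subset B_\sigma(w)\subset B_{4\tau}(z)$,
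\[
  \bH(z,\tau)^p\leq C\sigma^p\fint_{B_\sigma(w)}|H|^p\dd\|V\|\leq C\tau^{p\alpha}\,\sigma^{1/2}\fint_{B_\sigma(w)}|H|^p\dd\|V\| .
\]
Averaging in $\sigma$ gives $\bH(z,\tau)\leq C\tau^\alpha G(w)$. Inserting this in \eqref{eq:persist}, we obtain
\begin{equation}\label{eq:key}
  \bE(z,\rho(z))+\bH(z,\rho(z))\leq Cs(z)^\alpha\big(E+G(w)\big)\qquad\text{for all }w\in\spt V\cap B_{s(z)}(z),
\end{equation}
with $C$ independent of $\lambda$.

\step2{Area and curvature.}
Let $z\in B_r$ be in the closure of $\Sigma$, and write $s=s(z)$. Then $m(z)\geq Q/2$, so $\Theta(z,s)>c_0$ by the choice of $c_0$. By Step 1 and Lemma \ref{lem:flat}, we may apply Lemma \ref{lem:local} at $z$ with the optimal plane of $B_{\rho(z)}(z)$, and $\beta\leq C\bE(z,\rho(z))$. This shows that $\Sigma$ is a relatively closed smooth submanifold, and that
\begin{equation}\label{eq:area}
  \Haus^n(\Sigma\cap B_s(z))\leq Cs^n\leq C\|V\|(B_s(z)).
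\end{equation}
Moreover $|H_\Sigma|\leq C\beta/s$ in $B_s(z)$. We use \eqref{eq:key} and average in $w$:
\[
  \int_{\Sigma\cap B_s(z)}|H_\Sigma|^p\dd\Haus^n\leq Cs^{-1/2}\int_{B_s(z)}(E^p+G^p)\dd\|V\| .
\]
If $d(z)<2\lambda$, then $B_s(z)\subset A_{3\lambda}$ and $0<d\leq Cs$ on this ball. Summing over a Besicovitch cover, we get the area bound and
\[
  \int_{\Sigma\cap\{d<2\lambda\}}|H_\Sigma|^p\dd\Haus^n\leq C\int_{A_{3\lambda}\cap B_r}d^{-1/2}(E^p+G^p)\dd\|V\|\leq CE^p\sum_{i\geq0}(2^{-i}\lambda)^{1/2},
\]
where the last step is \eqref{eq:strip} on dyadic shells. This proves \eqref{eq:layer}, and in particular $H_\Sigma\in L^p(\Sigma)$.

\step3{No first variation is created on the sphere.}
Let $\xi$ be a smooth function which vanishes on $(-\infty,1]$ and equals one on $[2,\infty)$, and put $\xi_t:=\xi(d/t)$ for $t<\lambda/8$. Given $X\in C^1_c(B_1;\R^N)$, test the first variations of $V$ and of $\Sigma$ with $\xi_tX$. Letting $t\to0$ we find
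\[
  Q\int_\Sigma(\Div_\Sigma X+H_\Sigma\cdot X)\dd\Haus^n-\int_{B_r}(\Div_PX+H\cdot X)\dd\|V\|=\lim_{t\to0}I_t,
\]
where
\[
  I_t:=\int P\nabla\xi_t\cdot X\dd(V-Q|\Sigma|).
\]
In view of \eqref{eq:fv}, $V'\in\Vp(B_1)$ will follow once we show that $I_t\to0$.

Cover the shell $\{t\leq d\leq2t\}$ by balls $B^i=B_{t/20}(z_i)$ centered in it, in such a way that the balls $B_t(z_i)$ have bounded overlap and there is a subordinate partition of unity $\chi_i$ with $|D\chi_i|\leq C/t$. Note that $t/20\leq s(z_i)\leq t/10$. Write $I_t=\sum_iI_t^i$, where $I_t^i$ has the extra factor $\chi_i$. We call $i$ \emph{good} if $B_{t/2}(z_i)$ contains a point $w\in\spt V$ which satisfies \eqref{eq:Gmono} and $G(w)\leq t^{-\alpha/2}$, and \emph{bad} otherwise.

If $i$ is bad, then $G>t^{-\alpha/2}$ almost everywhere in $B_{t/2}(z_i)$. Also $\Haus^n(\Sigma\cap B^i)\leq C\|V\|(B_{t/2}(z_i))$ by \eqref{eq:area} and a covering argument. Therefore \eqref{eq:strip} gives
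\[
  \sum_{i\text{ bad}}|I_t^i|\leq\frac{C_X}t\,\|V\|\big(A_{3t}\cap\{G>t^{-\alpha/2}\}\big)\leq C_Xt^{p\alpha/2}.
\]

If $i$ is good and $w$ is as above, then $t/40\leq s(w)\leq t/8$, and $\Theta(w,s(w))>c_0$ for small $t$ by \eqref{eq:Gmono}. So $\|V\|(B_t(z_i))\geq ct^n$. Since $\|V\|(A_{3t})\leq Ct$, there are at most $Ct^{1-n}$ good indices. Step 1 applies with $z=w$, and \eqref{eq:key} shows that $V$ is $Ct^{\alpha/2}$-flat in $B_{\rho(w)}(w)$, where $10t\leq\rho(w)\leq Ct$. Let $S_i$ be an optimal plane for this ball. By Lemma \ref{lem:flat}, and by Lemma \ref{lem:local} applied at $z_i$,
\[
  \bF_{z_i,t/20}(V,Q|S_i|)+\bF_{z_i,t/20}(Q|\Sigma|,Q|S_i|)\to0\qquad\text{as }t\to0,
\]
uniformly over the good indices. After rescaling $B^i$ to the unit ball, the functions $t\chi_iP\nabla\xi_t\cdot X$ are uniformly bounded and uniformly Lipschitz. Hence $I_t^i=o(t^{n-1})$ uniformly, and the sum over the good indices also tends to zero.
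\end{proof}

\subsection{Excess decay}

Set $\Phi:=\bE+\bH$.

\begin{lemma}[excess improvement]\label{lem:improve}
There are $\vartheta_*\in(0,\frac1{20})$ and $\delta_*,C_*>0$ such that, if $V$ is minimizing and $\delta_*$-flat in $B_\rho(z)$, then
\[
  \Phi(z,\vartheta_*\rho)\leq\tfrac12\vartheta_*^\alpha\,\Phi(z,\rho)+C_*\mu^{1/p}\rho .
\]
\end{lemma}

\begin{proof}
\step1{Blow-up.}
The constant $\vartheta_*$ will be chosen at the end. Suppose that the claim fails for $\delta_*=1/j$ and $C_*=j$. We rescale the counterexamples and put them in standard position, obtaining minimizers $V_j$ in $B_1(z_j)$ with parameters $\mu_j$. Then $E_j:=\Phi(z_j,1)$ is positive and tends to zero, and $\mu_j=o(E_j^p)$. Let $h,f,\nu$ be given by Lemma \ref{lem:blowup}.

Each $V_j$ is $E_j$-flat in $B_1(z_j)$. Let $r_j$ be its good radius, which does not depend on $\lambda$, and $d_j:=r_j-|\cdot-z_j|$. We may assume that $z_j\to z_\infty$, $r_j\to r$ and $d_j\to d$. The set $D:=\pi\cap B_r(z_\infty)$ is a disc centered at $0$ of radius larger than $\frac1{10}$.

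\step2{Comparison.}
We claim that
\begin{equation}\label{eq:compare}
  \nu(B_r(z_\infty))\leq Q\int_D|f+\Delta\psi|^p\qquad\text{for all }\psi\in C^\infty_c(D;\R^k).
\end{equation}
Fix $\lambda<\lambda_0$ so small that $d>3\lambda$ on $\spt\psi$. For large $j$, let $\Sigma_j$ be the submanifold of Proposition \ref{prop:replace}. On $\{d_j>\lambda\}$ the scale of mollification is a constant $s_\lambda$. Lemma \ref{lem:local} with $S=\pi$ shows that in this region $\Sigma_j$ is the graph of a single function $g_j$, with $\|g_j\|_{C^3}\leq C_\lambda E_j$.

Since $V_j\to Q|\pi|$ and $\phi$ is radial, the vector $b$ tends to zero uniformly on these graphs. Hence \eqref{eq:fixed} reads $g_j(x)=\bar y(x,g_j(x))+o(E_j)$. By \eqref{eq:strong},
\[
  g_j/E_j\to h*\phi_\lambda,\qquad\text{where }\phi_\lambda(x):=s_\lambda^{-n}\phi(x/s_\lambda,0).
\]
Thanks to the $C^3$ bound, the convergence is locally $C^2$ in $\pi\cap\{d>\lambda\}$.

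Replace $g_j$ by $g_j+E_j\psi$. This does not change $\Sigma_j$ in $\{d_j<2\lambda\}$, and in $\{d_j\geq2\lambda\}$ the new surface has mean curvature $E_j(f*\phi_\lambda+\Delta\psi)+o(E_j)$. Taken with multiplicity $Q$ and joined to $V_j\res(B_1(z_j)\setminus B_{r_j}(z_j))$, it is a competitor for $V_j$. Minimality, \eqref{eq:layer} and $\mu_j=o(E_j^p)$ give
\[
  \nu(B_r(z_\infty))\leq\liminf_{j\to\infty}E_j^{-p}\int_{B_{r_j}(z_j)}|H_j|^p\dd\|V_j\|\leq Q\int_{D\cap\{d\geq2\lambda\}}|f*\phi_\lambda+\Delta\psi|^p+C\lambda^{1/2}.
\]
Letting $\lambda\to0$ proves \eqref{eq:compare}.

\step3{Decay.}
Combine \eqref{eq:compare} with \eqref{eq:lsc}. Taking $\psi=0$ shows that $\nu=Q|f|^p\Haus^n\res\pi$ in $B_r(z_\infty)$. It follows that $\psi=0$ minimizes $\int_D|f+\Delta\psi|^p$, so $|f|^{p-2}f$ is harmonic in $D$. As $\|f\|_{L^p}\leq1$, we get $|f|\leq C$ in $D_{1/15}$. Then $\Delta h=f$ and $\|h\|_{L^2}\leq1$ imply $\|h\|_{C^{1,\alpha'}(D_{1/20})}\leq C$, where $\alpha'=\frac{1+\alpha}2$. Using \eqref{eq:strong} with the Taylor polynomial of $h$ at $0$, we find
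\[
  \limsup_{j\to\infty}\frac{\bE(z_j,\vartheta_*)}{E_j}\leq C\vartheta_*^{\alpha'},\qquad
  \limsup_{j\to\infty}\frac{\bH(z_j,\vartheta_*)^p}{E_j^p}\leq\vartheta_*^{p-n}\nu\big(\overline B_{\vartheta_*}(z_\infty)\big)\leq C\vartheta_*^p .
\]
Here $C$ does not depend on $\vartheta_*$. Since $\alpha'>\alpha$, this contradicts $\Phi(z_j,\vartheta_*)>\frac12\vartheta_*^\alpha E_j$ if $\vartheta_*$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
Let $B_R(z_0)=B_1$, and let $o(1)$ denote quantities which tend to zero with $\eps$. By Lemma \ref{lem:density}, at a point $z\in\spt V$ the condition $\Theta(z,\kappa\rho)>c_0$ holds as soon as $\bH(z,\rho)$ is small. So $V$ is $\eps$-flat in $B_1$, and by Lemma \ref{lem:flat} it is $C\eps$-flat in $B_{1/4}(z)$ for all $z\in\spt V\cap B_{1/2}$. We iterate Lemma \ref{lem:improve} at the radii $\rho_i=\vartheta_*^i/4$, using Lemma \ref{lem:flat} at each step to recover the upper bound on the mass. This shows that
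\[
  V\text{ is }C\eps\rho_i^\alpha\text{-flat in }B_{\rho_i}(z)\qquad\text{for all }i\geq0\text{ and }z\in\spt V\cap B_{1/2},
\]
and \eqref{eq:morrey} follows.

Two observations apply to each of these balls and to $B_1$. Let $\rho$ be the radius, $\delta$ the flatness parameter and $S$ an optimal plane. First, by Lemmas \ref{lem:flat} and \ref{lem:density}, the part of $\spt V$ in the concentric ball of radius $\rho/2$ lies within $o(1)\rho$ of $S$. Second, if a plane $S'$ satisfies $\rho^{-n-2}\int\dist(\cdot,S')^2\dd\|V\|\leq C\delta^2$ on the ball, then its direction is within $C\delta$ of that of $S$. Indeed, Lemma \ref{lem:flat} and Chebyshev's inequality provide the vertices of a uniformly nondegenerate $n$-simplex of size $\rho$ which lie within $C\delta\rho$ of both planes.

Apply the second observation to consecutive radii and to nearby centers. The directions of the optimal planes of $B_{\rho_i}(z)$ converge, with error $C\eps\rho_i^\alpha$, to a plane $P_z$ such that
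\[
  |P_z-P_{z'}|\leq C\eps|z-z'|^\alpha .
\]
After a rotation, all these directions and that of the optimal plane of $B_1$ are within $C\eps$ of $\pi$. Given $z,z'\in\spt V\cap\overline B_{1/4}$, the first observation in a ball of radius comparable to $|z-z'|$ gives $|y-y'|\leq|x-x'|$. Thus $\spt V\cap\overline B_{1/4}$ is the graph of a Lipschitz function $u$ over a compact set $F$, with $|u|\leq o(1)$.

The set $F$ is $o(1)$-dense in $D_{1/6}$. Suppose that some $x\in D_{1/6}$ is not in $F$, let $x'\in F$ be a nearest point, and put $z'=(x',u(x'))$. For large $i$, the varifold $V$ is close in $B_{\rho_i/2}(z')$ to $Q$ times an almost horizontal plane which passes within $o(1)\rho_i$ of $z'$. Hence it has mass above $D_{|x-x'|}(x)$, which is impossible. So $F\supset D_{1/6}$.

Wherever $u$ is differentiable, the tangent plane of its graph is $P_z$. Therefore $u\in C^{1,\alpha}(D_{1/6})$. Finally, the bounds $\theta\geq Q$ and $\Theta(z,\rho_i)\leq Q+\frac12$ force $\theta=Q$.
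\end{proof}

\end{document}
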